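\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\Nm}{\mathrm{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\large\textbf{$\ell$-TORSION IN CLASS GROUPS\\ OF NUMBER FIELDS OF UNBOUNDED DEGREE}
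\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every $\ell$, we prove a power saving over the trivial bound for $\ell$-torsion in the class group of every number field of large root discriminant, uniformly in the degree. The main tools are a new bound for the theta functions of $\ell$-th powers of random ideals and the recent zero-free half-plane for Hecke $L$-functions of finite order.
\end{abstract}

\section{Introduction}

The purpose of this paper is to save a fixed power of the discriminant in the bound for $\ell$-torsion in class groups, for number fields of all degrees at once. Neither the exponent nor the root discriminant at which the saving takes effect depends on the degree.

Let $K$ be a number field of degree $n$. We write $D_K$ for its absolute discriminant, $\rd_K=D_K^{1/n}$ for its root discriminant, and $w_K$ for the number of roots of unity in $K$. For an integer $\ell\ge2$, let $\Cl_K[\ell]$ and $\Cl_K^\ell$ be the kernel and the image of the $\ell$-th power map on the class group $\Cl_K$. Every class contains an integral ideal of norm at most $D_K^{1/2}$, which gives the trivial bound
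\begin{equation}\label{trivial}
|\Cl_K[\ell]|\le|\Cl_K|\le\zeta(1+2\ep)^n D_K^{1/2+\ep}.
\end{equation}
For fixed $n$ and $\ell$, the exponent $1/2$ is expected to be replaceable by $0$; see \cite{BS96}. Assuming GRH, Ellenberg and Venkatesh \cite{EV07} showed that
\begin{equation}\label{ev}
|\Cl_K[\ell]|\ll_{n,\ell,\ep}D_K^{\frac12-\frac1{2\ell(n-1)}+\ep}.
\end{equation}

Much later work aimed to prove (\ref{ev}) without GRH for almost all fields in a family. Examples are \cite{EPW17}, \cite{PTW20}, and An's paper \cite{An20} on $D_4$-quartic fields, which is our starting point. For individual fields, a power saving for $\ell=2$ was found in \cite{BST20}, and a logarithmic saving for all $\ell$ in \cite{LZ25}. In 2026, following \cite{Ope26}, Cureton and Thorner \cite{CT26} and Liu \cite{Liu26} obtained a zero-free half-plane for all Hecke $L$-functions of finite order. This supplies the small primes needed in \cite{EV07}, and Frei, Sofos and Widmer \cite{FSW26} have deduced pointwise power savings from it.

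The dependence on the degree remains an obstacle, even under GRH. The factor saved in (\ref{ev}) is only about $\rd_K^{1/(2\ell)}$. When $n$ is large compared with $\log\rd_K$, this is less than the factor $\zeta(1+2\ep)^n$ in (\ref{trivial}). Thus (\ref{ev}) gives nothing for cyclotomic fields, division fields, or the upper layers of a tower. Our first main result removes this obstacle.

\begin{thm}\label{all}
For every integer $\ell\ge2$ and every $\ep>0$ there is a constant $C=C(\ell,\ep)$ such that every number field $K$, of any degree $n$, satisfies
\[
|\Cl_K[\ell]|\le C^nD_K^{\frac12-\frac1{2\ell^2}+\ep}.
\]
\end{thm}

Equivalently, $|\Cl_K[\ell]|\le D_K^{1/2-1/(2\ell^2)+\ep}$ whenever $\rd_K$ exceeds a bound depending only on $\ell$ and $\ep$. Our second result gives a larger saving when the degree is bounded by a power of $w_K$. The exponent is the one that (\ref{ev}) gives for quadratic fields.

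\begin{thm}\label{roots}
For every $\ell\ge2$, $\ep>0$ and $B\ge1$ there is a constant $C=C(\ell,\ep,B)$ such that every number field $K$ of degree $n\le w_K^B$ satisfies
\[
|\Cl_K[\ell]|\le C^nD_K^{\frac12-\frac1{2\ell}+\ep}.
\]
\end{thm}

For example, $|\Cl_K[\ell]|\le D_K^{1/2-1/(2\ell)+o(1)}$ as $m\to\infty$ if $K$ is the cyclotomic field $\Q(\zeta_m)$, a Kummer field $\Q(\zeta_m,a^{1/m})$ with $a\in\Q$, or the $m$-division field of an elliptic curve over $\Q$. Since $w_K\ge2$, fields of bounded degree are included as well. Among them are the $D_4$-quartic fields of \cite{An20}, for which the saving in (\ref{ev}) is $1/(6\ell)$.

Our third result gives a saving of order $1/\ell$ for all fields without real places.

\begin{thm}\label{imag}
For every $\ell\ge2$ and $\ep>0$ there is a constant $C=C(\ell,\ep)$ such that every totally imaginary number field $K$, of any degree $n$, satisfies
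\[
|\Cl_K[\ell]|\le C^nD_K^{\frac12-\frac1{548\ell}+\ep}.
\]
\end{thm}

\begin{rem}
These theorems fall well short of the conjectured exponent $0$, and they say nothing new when $\rd_K$ is small. We have not been able to prove a uniform saving of order $1/\ell$ for totally real fields. The only recent result that we use is the zero-free half-plane, quoted from \cite{Liu26} as Theorem \ref{qrh}. For Theorems \ref{all} and \ref{roots}, any fixed zero-free half-plane $\Re s>\sigma_0$ with $\sigma_0<1$ for Dedekind zeta functions would do, such as that of \cite{CT26}. The number $548$ depends on the value $\sigma_0=7/8$ and has not been optimized.
\end{rem}

\subsection*{Outline of the method}

Let $K\ne\Q$, let $R_K$ be its regulator, and put
\[
g=\tfrac12\log D_K=\tfrac n2\log\rd_K,\qquad v=\log\big(|\Cl_K^\ell|\,R_K/w_K\big).
\]
By Louboutin \cite{Lou00}, the residue of $\zeta_K$ at $1$ is at most $(eg/(n-1))^{n-1}$. The class number formula therefore gives
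\begin{equation}\label{cnf}
\log|\Cl_K[\ell]|\le g-v+n\log(e\log\rd_K).
\end{equation}
As in \cite{EV07}, the task is to bound $v$ from below by showing that $\ell$-th powers of small ideals are spread out in the Arakelov class group. In \cite{EV07} the ideals are so small that no two of these powers are close. Ellenberg \cite{Ell08} proposed using larger ideals and counting the close pairs. We bound the number of powers close to a \emph{typical} one, by means of theta functions.

A \emph{line bundle} is a pair $L=(\fa,t)$. Here $\fa$ is a fractional ideal, and $t=(t_\sigma)$ is a family of positive numbers indexed by the $n$ complex embeddings of $K$, with $t_{\bar\sigma}=t_\sigma$. Its degree and its set of \emph{sections} are
\[
\deg L=\sum_\sigma\log t_\sigma-\log\Nm\fa,\qquad H^0(L)=\{\alpha\in\fa:|\sigma\alpha|\le t_\sigma\text{ for all }\sigma\}.
\]
The \emph{divisor} of a nonzero $\alpha\in\fa$ is the integral ideal $\alpha\fa^{-1}$. The \emph{order} of $\alpha$ at a prime $\fp$ is the exponent of $\fp$ in its divisor. The divisor of a nonzero section has norm at most $e^{\deg L}$.

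We call a prime of $K$ \emph{simple} if its ramification index and residue degree over $\Q$ are both $1$. A \emph{pool at scale} $P\ge4$ is a set of at least $P/g^2$ simple primes with norms in $[P/2,P]$. The following theorem is the core of the paper. Its proof does not use $L$-functions.

\begin{thm}\label{key}
Suppose that $g\ge n\ge2$. Let $\cP$ be a pool at scale $P$. Let $\Delta$ be a line bundle that has, at every $\fp\in\cP$, sections of each of the orders $0,1,\dots,\ell-1$. Then
\[
v\ge\frac{g-\deg\Delta}{\ell}-O\Big(n+\log P+\frac{g\log g}{\log P}\Big),
\]
with an absolute implied constant.
\end{thm}

Theorems \ref{all}, \ref{roots} and \ref{imag} follow from three constructions of a bundle $\Delta$ of small degree.

\section{Motivation for the construction of the bundle $\Delta$}

Nothing in this section is needed for the proofs.

Consider a curve of genus $g$ in characteristic zero, with general points $x_1,\dots,x_k$. The divisor $\ell(x_1+\dots+x_k)$ has only constant sections as long as $\ell k\le g$. One proves this by adding the points one at a time, since a linear system has only finitely many inflection points. If the same held for number fields, the $\ell$-th powers of ideals of norm up to $e^{g/\ell}$ would be mostly far apart, and $v$ would be at least about $g/\ell$.

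The finiteness of the set of inflection points is proved by differentiation, and it can fail in positive characteristic; see \cite{SV86}. Without derivatives one sees only that allowing a \emph{simple} pole at a general prime creates few new sections. The bundle $\Delta$ makes up the difference, because multiplication by a section of order $j-1$ turns a pole of order $j$ into a simple pole.

There is an obvious element of order $1$ at a simple prime, namely the rational prime $p$ below it. It is a section of a bundle of degree $n\log p$, which is small compared with $g$ only if $\log p$ is small compared with $\log\rd_K$. However, the primes that we can guarantee are larger than a power of $n$. In large degree we must therefore find cheaper sections. The table shows where they come from; the degrees are given up to negligible terms.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Result & Source of the sections & $\deg\Delta$\\
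\hline
Theorem \ref{all} & relations between $\ell$-th powers of primes & $(1-1/\ell)g$\\
Theorem \ref{roots} & rational primes or sums of roots of unity & $0$\\
Theorem \ref{imag} & such relations, spread out modulo $3^a$ & at most $136g/137$\\
\hline
\end{tabular}
\end{center}

In the first and third rows, the sections are produced by the assumption that $v$ is small.

\section{Counting sections with theta functions}\label{theta}

The results of this section are collected first and proved afterwards. We assume throughout that $g\ge n\ge2$. Implied constants are absolute unless a subscript is shown.

The product of line bundles is $(\fa,t)\otimes(\fa',t')=(\fa\fa',tt')$. Under this product degrees add, sections multiply, and orders add. The trivial bundle is $\cO=(\cO_K,1)$. For $L=(\fa,t)$, an ideal $\fc$ and a real number $\rho>0$, we write
\[
L(\fc)=(\fa\fc^{-1},t),\qquad L[\rho]=(\fa,\rho t).
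\]
These have degrees $\deg L+\log\Nm\fc$ and $\deg L+n\log\rho$. Following van der Geer and Schoof \cite{GS00}, put
\[
\|x\|_L^2=\sum_\sigma|\sigma x|^2/t_\sigma^2,\qquad\theta(L)=\sum_{x\in\fa}e^{-\pi\|x\|_L^2}\ge1.
\]
The lattice $\fa$ has covolume $e^{g-\deg L}$ for this norm. Let $\fd$ be the different of $K$, and let $L^\dagger=(\fd^{-1}\fa^{-1},t^{-1})$, which has degree $2g-\deg L$. Poisson summation gives the Riemann--Roch formula
\begin{equation}\label{rr}
\theta(L)=e^{\deg L-g}\,\theta(L^\dagger).
\end{equation}

\begin{lem}\label{basic}
We have $\theta(\cO)\le2\cdot3^n$. If $L$ has a section with divisor $\fc$, then
\[
|H^0(L)|\le e^{\pi n}\,\frac{e^{\deg L}}{\Nm\fc}\,\theta(\cO(\fc)),
\]
and at most $e^{\deg L+O(n)}/\Nm\fc$ sections of $L$ have divisor $\fc$.
\end{lem}

The next lemma is a form of the volume argument of \cite{EV07}.

\begin{lem}\label{pigeon}
Let $\cA$ be a nonempty set of nonzero integral ideals of norm at most $Y$. There is a line bundle of degree $\ell\log Y+n$ with at least $|\cA|e^{-v}$ sections whose divisors lie in $\{\fc^\ell:\fc\in\cA\}$.
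\end{lem}

The following two lemmas treat simple poles and higher poles.

\begin{lem}\label{simple}
Let $\cP$ be a pool at scale $P$, and suppose that $0\le\deg L\le g-\log P$. Then
\[
\frac1{|\cP|}\sum_{\fp\in\cP}\frac{\theta(L(\fp))}{\theta(L)}\le5g^3.
\]
\end{lem}

\begin{lem}\label{compare}
Let $j\ge1$, and suppose that $\Delta$ has a section of order $j-1$ at $\fp$. Then for every line bundle $L$,
\[
\frac{\theta(L(\fp^j))}{\theta(L(\fp^{j-1}))}\le\frac{\theta((L\otimes\Delta)(\fp))}{\theta(L\otimes\Delta)}.
\]
\end{lem}

Neither of these two lemmas loses a factor exponential in $n$. This matters because we apply them once for each prime factor of an ideal, and a single prime may have norm far smaller than $e^n$. Together they give our substitute for the statement about general points on a curve.

\begin{prop}\label{generic}
Let $\cP$ and $\Delta$ be as in Theorem \ref{key}. Let $k\ge1$ satisfy $\deg\Delta+(k\ell+1)\log P\le g$, or let $k=0$. If $\fc$ is the product of $k$ independent uniformly random elements of $\cP$, then
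\[
\E\log\theta(\cO(\fc^\ell))\le\log\theta(\cO)+k\ell\log(5g^3).
\]
\end{prop}

\medskip
\noindent\textbf{Proofs of the lemmas and the proposition}

\begin{proof}[Proof of Lemma \ref{basic}]
By the inequality of arithmetic and geometric means, a nonzero $x\in\cO_K$ has $\|x\|_\cO\ge\sqrt n$. By packing balls, at most $(2r+1)^n$ integers have $\|x\|_\cO\le r\sqrt n$. Hence
\[
\theta(\cO)\le\sum_{r\ge1}(3r)^ne^{-\pi(r-1)^2n}\le2\cdot3^n.
\]

We record two further facts. First, $|H^0(M)|\le e^{\pi n}\theta(M)$ for every line bundle $M$, since sections have $\|x\|_M^2\le n$. Second, increasing the radii of a bundle decreases the theta function on the right of (\ref{rr}). Therefore
\begin{equation}\label{radii}
\theta(\fb,u)\le\theta(\fb,1)\prod_\sigma u_\sigma\qquad\text{if all }u_\sigma\ge1.
\end{equation}

Let $\alpha$ be a section of $L=(\fa,t)$ with divisor $\fc$. Division by $\alpha$ identifies $L$ with $(\fc^{-1},u)$, where $u_\sigma=t_\sigma/|\sigma\alpha|\ge1$ and $\prod u_\sigma=e^{\deg L}/\Nm\fc$. The bound for $|H^0(L)|$ follows from (\ref{radii}) with $\fb=\fc^{-1}$. The sections with divisor $\fc$ become units, so they lie in $H^0(\cO_K,u)$. The last claim follows from (\ref{radii}) with $\fb=\cO_K$.
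\end{proof}

\begin{proof}[Proof of Lemma \ref{pigeon}]
There is a fractional ideal $\fa$ such that $\fa\fc^\ell$ is principal for at least $|\cA|/|\Cl_K^\ell|$ ideals $\fc\in\cA$. For each of them write $\fa\fc^\ell=(\beta_\fc)$.

Let $r$ be the unit rank. Choose embeddings $\sigma_0,\dots,\sigma_r$ representing the infinite places, with local degrees $n_0,\dots,n_r$. In the coordinates $z_i=n_i\log t_{\sigma_i}$, the bundles $(\fa,t)$ of degree $d=\ell\log Y+n$ form an affine hyperplane $H\subset\R^{r+1}$. We give $H$ the measure $dz_1\cdots dz_r$, or mass $1$ if $r=0$. The units act on $H$ by translations, with kernel of order $w_K$, and the quotient has measure $R_K$.

The element $\beta_\fc$ is a section of $(\fa,t)$ exactly when $z_i\ge n_i\log|\sigma_i\beta_\fc|$ for all $i$. These conditions define a simplex in $H$ of measure
\[
(d-\ell\log\Nm\fc)^r/r!\ge n^r/r!\ge1.
\]
Sum over the unit multiples of $\beta_\fc$ and unfold. We find that the number of sections with divisor $\fc^\ell$ has mean at least $w_K/R_K$ on the quotient. Now sum over $\fc$, and choose a bundle at which the total is at least its mean.
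\end{proof}

\begin{proof}[Proof of Lemma \ref{simple}]
Write $M=L^\dagger=(\fb,u)$. Let $X$ be the random element of $\fb$ that takes the value $x$ with probability $e^{-\pi\|x\|_M^2}/\theta(M)$. By (\ref{rr}),
\begin{equation}\label{prob}
\frac{\theta(L(\fp))}{\theta(L)}=\Nm\fp\cdot\Pr(X\in\fb\fp),\qquad\Pr(X=0)=\frac1{\theta(M)}\le e^{\deg L-g}\le\frac1P.
\end{equation}
Also by (\ref{rr}), the function $\rho^{-n}\theta(M[\rho])$ is nonincreasing in $\rho$. Differentiating at $\rho=1$ gives Banaszczyk's inequality $\E\|X\|_M^2\le n/(2\pi)$; see \cite{Ban93}.

If $X\ne0$, then
\[
\log\Nm(X\fb^{-1})=\deg M+\sum_\sigma\log\frac{|\sigma X|}{u_\sigma}\le2g+\tfrac12\|X\|_M^2.
\]
The number of primes dividing $X\fb^{-1}$ is at most this quantity divided by $\log2$. Since $|\cP|\le nP$ and $n\le g$, we obtain
\[
\sum_{\fp\in\cP}\Pr(X\in\fb\fp)\le\frac{|\cP|}P+\frac{2g+n/(4\pi)}{\log2}\le5g.
\]
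The lemma follows from (\ref{prob}) and $|\cP|\ge P/g^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{compare}]
For a lattice $\Lambda$ in a real vector space and a positive definite quadratic form $Q$, put
\[
f_{\Lambda,Q}(x)=\sum_{y\in\Lambda}e^{-\pi Q(x+y)}\Big/\sum_{y\in\Lambda}e^{-\pi Q(y)}.
\]
We use two monotonicity theorems of Regev and Stephens-Davidowitz \cite[Section 4]{RS17}. For every $x$,
\[
f_{\Lambda,Q}(x)\le f_{\Lambda,Q'}(x)\ \text{ if }Q'\le Q,\qquad f_{\Lambda,Q}(x)\le f_{\Lambda',Q}(x)\ \text{ if }\Lambda\subset\Lambda'.
\]
Here $Q'$ is again positive definite and $\Lambda'$ is again a lattice.

Let $L=(\fa,t)$ and $\Delta=(\fb,u)$, and let $\varpi$ be the given section. On $K\otimes\R$ consider the forms
\[
Q(x)=\|x\|_L^2,\qquad Q_1(x)=\|x\|_{L\otimes\Delta}^2,\qquad Q'(x)=Q_1(\varpi x).
\]
Then $Q'\le Q$, because $|\sigma\varpi|\le u_\sigma$. Put $\Lambda=\fa\fp^{1-j}$. Since $\varpi\in\fb\fp^{j-1}$, we have $\Lambda\subset\varpi^{-1}\fa\fb$. Consequently
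\[
f_{\Lambda,Q}(x)\le f_{\Lambda,Q'}(x)\le f_{\varpi^{-1}\fa\fb,Q'}(x)=f_{\fa\fb,Q_1}(\varpi x).
\]
The order of $\varpi$ is exactly $j-1$, so multiplication by $\varpi$ induces a bijection
\[
\fa\fp^{-j}/\fa\fp^{1-j}\longrightarrow\fa\fb\fp^{-1}/\fa\fb.
\]
Summing the inequality over $x\in\fa\fp^{-j}/\fa\fp^{1-j}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
There is nothing to prove if $k=0$. Condition on the first $i<k$ primes $\fp_1,\dots,\fp_i$, and put $L=\cO((\fp_1\cdots\fp_i)^\ell)$. Multiplying the inequalities of Lemma \ref{compare} for $j=1,\dots,\ell$ gives, for every $\fp\in\cP$,
\[
\log\frac{\theta(L(\fp^\ell))}{\theta(L)}\le\ell\log\frac{\theta((L\otimes\Delta)(\fp))}{\theta(L\otimes\Delta)}.
\]
We have $\deg\Delta\ge0$, since $\Delta$ has a nonzero section. Thus $0\le\deg(L\otimes\Delta)\le g-\log P$. By Jensen's inequality and Lemma \ref{simple}, the right side has mean at most $\ell\log(5g^3)$ over $\fp\in\cP$. It remains to sum over $i$.
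\end{proof}

\section{Proof of Theorem \ref{key}}

Let
\[
k=\max\Big\{0,\Big\lfloor\frac{g-\deg\Delta-\log P}{\ell\log P}\Big\rfloor\Big\}.
\]
Then Proposition \ref{generic} applies, and
\begin{equation}\label{k}
k\log P\ge\frac{g-\deg\Delta}\ell-2\log P,\qquad k\ell\le\frac g{\log P}.
\end{equation}
Since $\log\theta\ge0$, Markov's inequality shows that for at least half of the $k$-tuples from $\cP$, the product $\fc$ satisfies
\begin{equation}\label{good}
\log\theta(\cO(\fc^\ell))\le2\log\theta(\cO)+2k\ell\log(5g^3)\ll n+k\ell\log g.
\end{equation}
Let $\cA$ be the set of these products. Each of them comes from at most $k!\le g^k$ tuples, so $|\cA|\ge\frac12(P/g^3)^k$.

By Lemma \ref{pigeon} with $Y=P^k$, there is a bundle $L$ of degree $k\ell\log P+n$ with $|H^0(L)|\ge|\cA|e^{-v}$. It has a section with divisor $\fc^\ell$ for some $\fc\in\cA$, and $\Nm\fc\ge(P/2)^k$. By Lemma \ref{basic} and (\ref{good}),
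\[
\log|H^0(L)|\le(\pi+1)n+k\ell\log2+\log\theta(\cO(\fc^\ell))\ll n+k\ell\log g.
\]
Comparing the two bounds for $|H^0(L)|$, we find that
\[
v\ge k\log P-O(n+k\ell\log g).
\]
The theorem now follows from (\ref{k}). \qed

\section{Proof of Theorem \ref{all}}\label{pfall}

From now on we fix $\ell$ and a small parameter $\eta>0$, and also $B$ in the case of Theorem \ref{roots}. We assume that $\rd_K$ is large in terms of these parameters only. The symbol $o(g)$ denotes a quantity whose ratio to $g$ tends to $0$ as $\rd_K\to\infty$, uniformly in $K$ and in particular in $n$. Thus $n$, $\log g$ and $n\log\log\rd_K$ are all $o(g)$.

When $\rd_K$ is bounded, the three theorems follow from (\ref{trivial}) by enlarging $C$. By (\ref{cnf}), the exponent $\frac12-\delta+\ep$ therefore follows once we prove, for all sufficiently small $\eta$, that
\begin{equation}\label{goal}
v\ge2\delta g-O(\eta g)-o(g).
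\end{equation}

We first need a supply of primes.

\begin{thm}[{Liu \cite[Main theorem]{Liu26}}]\label{qrh}
For every number field $K$ and every Hecke character $\chi$ of $K$ of finite order, $L(s,\chi)$ has no zero with $\Re s>7/8$.
\end{thm}

Fix a smooth function $W\ge0$ supported in $[\frac12,1]$ with integral $1$.

\begin{lem}\label{primes}
Let $m=3^a$ with $a\ge0$, let $\chi$ be a character of the ray class group of $K$ modulo $m$, and let $P\ge9$. Then
\[
\sum_{\fp\ \mathrm{simple}}\chi(\fp)W\Big(\frac{\Nm\fp}P\Big)\log\Nm\fp=\mathbf 1_{\chi=1}P+O\big(P^{7/8}\log(D_Km^n)\big).
\]
In particular, if $P\ge g^9$, the simple primes with norm in $[P/2,P]$ satisfy $\sum\log\Nm\fp\gg P$, and they form a pool at scale $P$.
\end{lem}

\begin{proof}
Put $\mathcal L=\log(D_Km^n)$, so that $n\le\mathcal L$. Replace $\chi$ by the primitive character inducing it, and consider first the corresponding sum over all prime powers. Express it as an integral of $-L'/L$ against the Mellin transform of $W$, and move the contour to $\Re s=-\frac12$.

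The number of nontrivial zeros within distance $1$ of height $T$ is $O(\mathcal L+n\log(|T|+2))$, and $L'/L$ satisfies the same bound at $-\frac12+iT$. The constants are absolute; see \cite[Sections 5 and 6]{LO77}. The order of vanishing at $s=0$ is at most $n$. By Theorem \ref{qrh}, the sum over prime powers is therefore $\mathbf 1_{\chi=1}P+O(P^{7/8}\mathcal L)$.

The terms whose norm is not prime contribute $O(n\sqrt P)$. The primes with ramification index greater than $1$ divide the different, so they contribute $O(\log D_K)$. For the last assertion take $m=1$ and $\chi=1$.
\end{proof}

Next we show how to obtain a section of order exactly $1$. The point is that the surjection $\Z/p^2\Z\to\Z/p\Z$ does not split.

\begin{lem}\label{carry}
Let $\fp$ be simple and let $\Gamma=(\fa,t)$. If $H^0(\Gamma)$ meets every class of $\fa/\fa\fp$, then $\Gamma[3]$ has sections of orders $0$ and $1$ at $\fp$.
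\end{lem}

\begin{proof}
Let $p=\Nm\fp$, and choose a section $s_1$ of order $0$. Choose sections $s_i\equiv is_1\pmod{\fa\fp}$ for $1<i<p$, and put $s_0=s_p=0$. The elements $s_i+s_1-s_{i+1}$, for $0\le i<p$, are sections of $\Gamma[3]$ and lie in $\fa\fp$. Their sum is $ps_1$, which has order exactly $1$. Hence one of them has order exactly $1$.
\end{proof}

\begin{prop}\label{unif}
Suppose that $\deg\Gamma\le g$ and $|H^0(\Gamma)|\ge e^{2\eta g}$. Then there are a pool $\cP$ at a scale $P\in[e^{\eta g/2},e^{\eta g}]$ and a number $1\le\rho\ll1/\eta$ such that $\Gamma[\rho]$ has sections of orders $0$ and $1$ at every $\fp\in\cP$.
\end{prop}

\begin{proof}
We use the argument of Gallagher's larger sieve \cite{Gal71}. Let $\Gamma=(\fa,t)$ and $N=|H^0(\Gamma)|$, and let $\nu(\fp)$ be the number of classes of $\fa/\fa\fp$ that contain a section. If $\Nm\fp\le e^{\eta g}$, then $\nu(\fp)\le N/2$. In this case at least $N^2/\nu(\fp)-N\ge N^2/(2\nu(\fp))$ ordered pairs of distinct sections are congruent modulo $\fa\fp$.

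The difference of two distinct sections is a section of $\Gamma[2]$, so its divisor has norm at most $2^ne^g\le e^{2g}$. Summing over pairs gives
\[
\sum_{\Nm\fp\le e^{\eta g}}\frac{\log\Nm\fp}{\nu(\fp)}\le4g.
\]
The range $[e^{\eta g/2},e^{\eta g}]$ contains $\gg\eta g$ disjoint intervals $[P/2,P]$. We choose one whose contribution to this sum is $O(1/\eta)$.

For $c>0$, the primes in this interval with $\nu(\fp)<c\eta P$ then satisfy $\sum\log\Nm\fp\ll cP$. Take $c$ to be a small absolute constant. By Lemma \ref{primes}, there remain $\gg P/\log P$ simple primes with $\nu(\fp)\ge c\eta P$. These form a pool $\cP$.

For $\fp\in\cP$ the group $\fa/\fa\fp$ has prime order at most $P$. By the Cauchy--Davenport theorem, there is an integer $b\ll1/\eta$ such that each class contains a sum of $b$ sections of $\Gamma$. Apply Lemma \ref{carry} to $\Gamma[b]$, and take $\rho=3b$.
\end{proof}

For $P$ in the range of Proposition \ref{unif}, the error term in Theorem \ref{key} is $O(\eta g)+o(g)$.

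We now prove (\ref{goal}) with $\delta=1/(2\ell^2)$. We may assume that $v<g/\ell^2-3\eta g$, since otherwise we are done. Let $Y=e^{g/\ell^2}$, and let $\cA$ be the set of simple primes with norm in $[Y/2,Y]$. By Lemmas \ref{primes} and \ref{pigeon}, there is a bundle $\Gamma$ with
\[
\deg\Gamma=g/\ell+n\le g,\qquad|H^0(\Gamma)|\ge e^{3\eta g-o(g)}\ge e^{2\eta g}.
\]
Take $\cP$ and $\rho$ from Proposition \ref{unif}, and put $\Delta=\Gamma[\rho]^{\otimes(\ell-1)}$. Products of sections of orders $0$ and $1$ give sections of $\Delta$ of all orders $0,\dots,\ell-1$ at every $\fp\in\cP$. Moreover $\deg\Delta=(1-1/\ell)g+o(g)$. Theorem \ref{key} yields
\[
v\ge g/\ell^2-O(\eta g)-o(g),
\]
as required. \qed

\section{Proof of Theorem \ref{roots}}

Let $\eta\le1/9$ and $P=g^{1/\eta}$. By Lemma \ref{primes}, the simple primes with norm in $[P/2,P]$ form a pool $\cP$. We claim that there is $\rho\ge1$ with $n\log\rho=o(g)$ such that $\cO[\rho]$ has sections of orders $0$ and $1$ at every $\fp\in\cP$.

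Suppose first that $n\le\log\rd_K$. We take $\rho=P$ and use the sections $1$ and $\Nm\fp$. Here $g\le(\log\rd_K)^2$, so $n\log\rho\le(2n/\eta)\log\log\rd_K=o(g)$.

Suppose next that $n>\log\rd_K$. Then $g\le n^2\le w_K^{2B}$. Let $\fp\in\cP$ and $p=\Nm\fp$. Since $\fp$ is unramified and $p>2$, the roots of unity of $K$ are distinct modulo $\fp$. They reduce to a subgroup $H\subset\F_p^\times$ of order $w_K\ge p^{\eta/(2B)}$.

By the theorem of Bourgain, Glibichuk and Konyagin \cite{BGK06}, for each $c>0$ there is $c'>0$ such that
\[
\max_{a\in\F_p^\times}\Big|\sum_{x\in H}e^{2\pi iax/p}\Big|\le|H|p^{-c'}
\]
for all large primes $p$ and all subgroups $H\subset\F_p^\times$ of order at least $p^c$. Take $c=\eta/(2B)$, and fix an integer $b>1/c'$. By Fourier inversion, every element of $\F_p$ is a sum of $b$ elements of $H$. Thus $H^0(\cO[b])$ meets every class modulo $\fp$. Lemma \ref{carry} proves the claim with $\rho=3b$.

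In both cases we apply Theorem \ref{key} to $\Delta=\cO[\rho]^{\otimes(\ell-1)}$, which has degree $o(g)$. Since $g\log g/\log P=\eta g$ and $\log P=o(g)$, we obtain (\ref{goal}) with $\delta=1/(2\ell)$. \qed

\section{Proof of Theorem \ref{imag}}

In Section \ref{pfall} we needed $\ell-1$ factors to reach all orders below $\ell$. For totally imaginary $K$ we construct a bundle with so many sections that $17$ factors suffice. Put
\[
y=\frac g{137\ell}.
\]
We assume that $v\le y/2$ and derive a contradiction. This proves (\ref{goal}) with $\delta=1/(548\ell)$. We take $\eta\le1/(2000\ell)$.

\begin{prop}\label{dense}
There is a line bundle $\Gamma$ with $\deg\Gamma=8\ell y+o(g)$ and $|H^0(\Gamma)|\ge e^{\ell y-o(g)}$.
\end{prop}

\begin{proof}
Let $a=\lceil2y/(n\log3)\rceil$ and $m=3^a$, so that $n\log m=2y+O(n)$. Let $A$ be the ray class group modulo $m$. We first bound its subgroup $A^\ell$ of $\ell$-th powers from below.

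Let $U$ be the kernel of $(\cO_K/m)^\times\to(\cO_K/3)^\times$. By the $3$-adic logarithm, $U\cong(\Z/3^{a-1}\Z)^n$. The kernel of $U\to A$ consists of classes of global units. Since $K$ is totally imaginary, every subgroup of $\cO_K^\times$ can be generated by $n/2$ elements. This kernel therefore has order at most $3^{(a-1)n/2}$. As $|U^\ell|\ge\ell^{-n}|U|$, we get
\[
|A^\ell|\ge\ell^{-n}3^{(a-1)n/2}=e^{y-o(g)}.
\]

Let $Y=e^{4y}$, and give each simple prime $\fp$ the weight $W(\Nm\fp/Y)\log\Nm\fp$. For a coset $z\in A/A[\ell]$, let $S(z)$ be the total weight of the primes in $z$. There are $|A^\ell|$ cosets. Lemma \ref{primes} and Parseval's identity give
\[
\sum_zS(z)\gg Y,\qquad\sum_zS(z)^2\ll\frac{Y^2}{|A^\ell|}+Y^{7/4}g^2.
\]
By the Cauchy--Schwarz inequality, $S(z)>0$ for at least $e^{y-o(g)}$ cosets. Hence there is a set $\cA$ of at least $e^{y-o(g)}$ primes, with norms in $[Y/2,Y]$, whose $\ell$-th powers are distinct in $A$.

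Lemma \ref{pigeon} gives a bundle $L=(\fa,t)$ of degree $4\ell y+n$ with at least $e^{y/2-o(g)}$ sections whose divisors have the form $\fp^\ell$, $\fp\in\cA$. By Lemma \ref{basic}, each such divisor belongs to at most $e^{o(g)}$ sections. We can therefore choose a set $F$ of at least $e^{y/2-o(g)}$ of these sections with distinct divisors.

The elements of $F$ are distinct modulo $m\fa$. Indeed, their divisors are prime to $3$. So if $\alpha\equiv\alpha'\pmod{m\fa}$, then $\alpha/\alpha'\equiv1$ modulo $m$, and the two divisors have the same class in $A$.

It follows that the sums
\[
\alpha_0+\alpha_1m+\dots+\alpha_{2\ell-1}m^{2\ell-1}\qquad(\alpha_i\in F)
\]
are all distinct. They are sections of $\Gamma=L[m^{2\ell}]$, which has degree $8\ell y+o(g)$. Their number is $|F|^{2\ell}\ge e^{\ell y-o(g)}$.
\end{proof}

\begin{prop}\label{orders}
There is a line bundle $\Gamma'$ with $\deg\Gamma'\le8\ell y+o(g)$ and $|H^0(\Gamma')|\ge e^{2\eta g}$ that has the following property. For every prime $\fp$ with $\Nm\fp\le e^{\eta g}$ and every $1\le j\le\ell$, at least $j/9$ of the integers $0,\dots,j-1$ occur as orders at $\fp$ of sections of $\Gamma'$.
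\end{prop}

\begin{proof}
Write the bundle of Proposition \ref{dense} as $\Gamma=(\fa,u)$. Let $\Omega\subset K\otimes\R$ be the symmetric convex body defined by $|\sigma x|\le u_\sigma$ for all $\sigma$. For $x\in K\otimes\R$ and a nonzero integral ideal $\fb$, put
\[
\phi(x)=\frac{\mathrm{vol}(\Omega\cap(\Omega+x))}{\mathrm{vol}(\Omega)},\qquad\Phi(\fb)=\sum_{x\in\fa\fb}\phi(x)\ge1.
\]
The function $\phi$ takes values in $[0,1]$ and vanishes outside $2\Omega$. On $\Omega$ it is at least $2^{-n}$, because there $\Omega\cap(\Omega+x)$ contains $\frac12(\Omega+x)$.

The periodization of $\phi$ by any lattice is an autocorrelation on the quotient torus. By the Cauchy--Schwarz inequality it is largest at $0$. Splitting $\fa\fb$ into cosets of $\fa\fb\fp$, we obtain
\begin{equation}\label{step}
\Phi(\fb)\le\Nm\fp\cdot\Phi(\fb\fp)\qquad\text{for all }\fb\text{ and }\fp.
\end{equation}

We have $\Phi(\cO_K)\ge2^{-n}|H^0(\Gamma)|\ge e^{\ell y-o(g)}$. If $\Phi(\fb)>1$, then $\fb$ divides the divisor of a section of $\Gamma[2]$, so $\Nm\fb\le2^ne^{\deg\Gamma}$. Among these finitely many ideals choose $\fb$ to maximize $\Phi(\fb)\,\Nm\fb^{1/9}$, and put $\Gamma'=(\fa\fb,2u)$. Then $\deg\Gamma'\le8\ell y+o(g)$, and
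\begin{equation}\label{large}
|H^0(\Gamma')|\ge\Phi(\fb)\ge\Phi(\cO_K)\,\Nm\fb^{-1/9}\ge e^{\ell y/9-o(g)}=e^{g/1233-o(g)}\ge e^{\ell\eta g}.
\end{equation}
Since $\ell\ge2$, this gives the required number of sections.

Let $\Nm\fp\le e^{\eta g}$ and $1\le j\le\ell$. We have
\[
\Phi(\fb)/\Phi(\fb\fp^j)\ge\Nm\fp^{j/9}.
\]
This follows from the choice of $\fb$ if $\Phi(\fb\fp^j)>1$, and from (\ref{large}) otherwise. The left side is the product of the ratios $\Phi(\fb\fp^i)/\Phi(\fb\fp^{i+1})$ for $0\le i<j$. Each ratio is at most $\Nm\fp$ by (\ref{step}), and it equals $1$ unless $\Gamma'$ has a section of order $i$ at $\fp$. So such a section exists for at least $j/9$ values of $i$.
\end{proof}

Apply Proposition \ref{unif} to $\Gamma'$, obtaining a pool $\cP$ and a number $\rho$. Fix $\fp\in\cP$. Let $S$ consist of the orders at $\fp$ of the nonzero sections of $\Gamma'[\rho]$, together with all integers that are at least $\ell$. Then $S$ contains $0$ and $1$. For $1\le j<\ell$, Proposition \ref{orders} gives
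\[
|S\cap[1,j]|\ge\max\{1,\lceil(j+1)/9\rceil-1\}=\max\{1,\lfloor j/9\rfloor\}\ge j/17.
\]
The bound $j/17$ persists for $j\ge\ell$, so $S$ has Schnirelmann density at least $1/17$.

Mann's theorem \cite{Man42} states that the sum of two sets of nonnegative integers containing $0$, with Schnirelmann densities $d_1$ and $d_2$, has density at least $\min\{1,d_1+d_2\}$. Hence every nonnegative integer is a sum of $17$ elements of $S$. For an integer less than $\ell$, all the summands are orders of sections. The bundle $\Delta=\Gamma'[\rho]^{\otimes17}$ therefore satisfies the hypothesis of Theorem \ref{key}, and $\deg\Delta\le136\ell y+o(g)$. We conclude that
\[
v\ge\frac{g-136\ell y}\ell-O(\eta g)-o(g)=y-O(\eta g)-o(g).
\]
If $\eta$ is small enough in terms of $\ell$, this contradicts $v\le y/2$. \qed

\end{document}
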